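# The singular support of modules for Iwasawa algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any compact $p$-adic Lie group. To each finitely generated module over the mod $p$ Iwasawa algebra of $G$ we attach a singular support. Its points are linear forms on the Lie algebra with values in a period ring of characteristic zero. We prove that the canonical dimension of the module is at least half the dimension of every coadjoint orbit meeting the singular support. When $G$ is reductive, the modules with nilpotent singular support form a Serre subcategory, and we prove that the canonical dimension of such a module is exactly half the dimension of a nilpotent orbit. Reductions of Banach representations with an infinitesimal character lie in this subcategory. There is no restriction on $p$.

## Introduction

Fix a prime $p$ and a field $k$ of characteristic $p$. The dual of a smooth admissible $k$-representation of a $p$-adic Lie group is a finitely generated module $M$ over the Iwasawa algebra $kG$ of a compact open subgroup. The basic measure of its size is the canonical dimension $\mathrm{Cdim}(M)$, also called the GK-dimension of the representation.

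In characteristic zero, dimensions of this kind are governed by coadjoint orbits. For enveloping algebras this comes from the theorems of Gabber and Joseph ([Gab81], [KL00, Chapter 9]). For smooth complex representations it comes from the wave front set [How74]. A $kG$-module does have a characteristic variety, but that variety lives in characteristic $p$ and depends on a choice of lattice. Ardakov and Brown [AB06, §5] observed that the usual Poisson arguments break down for it, and asked whether it can be refined so as to carry more information.

The results so far concern either characteristic zero or very small cases. Ardakov–Wadsley [AW13] and Ardakov–Johansson [AJ16] proved a Bernstein inequality for semisimple groups after inverting $p$. Modulo $p$, Ardakov [Ard04] and Timmins [Tim26] excluded canonical dimension one for most split simple groups. For $GL_2(F)$ and its inner form, Sorgdrager [Sor26] introduced a Casimir condition extending that of [BHHMS23], and Zhao [Zha26] showed that infinite-dimensional modules satisfying it have dimension $[F:\mathbb Q_p]$. For $GL_2(F)$ this gives finite length results [DLLM26].

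In this article we construct a refinement of the kind Ardakov and Brown asked for, for every $G$ and every $M$. The subgroups $G^{p^n}$ become more nearly commutative as $n$ grows, and Frobenius identifies their Iwasawa algebras approximately with one another. In the limit, $M$ has a spectrum consisting of characters $\chi$ of the additive group of the Lie algebra $\mathfrak g$, with values in valued fields of characteristic $p$. Taking the logarithm of the Teichmüller lift turns $\chi$ into a point of $\mathfrak g^*$ over a field of characteristic zero. Such a point has an ordinary coadjoint orbit, and we show that these orbits control $\mathrm{Cdim}(M)$.

Several ingredients have antecedents.

- The lower bound counts endomorphisms of a finite-dimensional piece of $M$, as in Joseph's proof of Bernstein's inequality. It separates cosets by conjugating with elements of deep subgroups, an idea from [AWZ08] and [Ard12].
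- The estimate that makes the count sharp is the interpolation lemma of Section 4. Its one-variable case is a Vandermonde estimate of the kind used in [Ars24].
- The upper bound is a dimension count on the Fargues–Fontaine curve, suggested by Laumon's global nilpotent cone [Lau88] and the Jacobian criterion of [FS21]. Higgs bundles on this curve are also studied in [Fon26].
- The comparison with Banach representations starts from a filtration argument of [ST03] and [Sor26].

We do not determine which nilpotent orbits occur, nor the Krull dimension of $kG$ in general.

## 1. Main results

Let $G$ be a compact $p$-adic Lie group, with $\mathbb Q_p$-Lie algebra $\mathfrak g$ of dimension $D\ge1$. Modules are finitely generated and non-zero. Throughout, $F$ denotes a finite extension of $\mathbb Q_p$.

The *singular support* $\mathrm{SS}(M)$ of a $kG$-module $M$ is given in Definition 3.4. It consists of linear maps $\theta:\mathfrak g\to B^{\varphi=p}$, where $B$ is the period ring of a valued field of characteristic $p$. Its Zariski closure is the *associated variety* $\mathrm{AV}(M)$, a closed $G$-stable cone in the $\mathbb Q_p$-variety $\mathfrak g^*$. Both are unchanged on restriction to open subgroups, and both are additive in exact sequences (Proposition 3.5). We write $\mathrm{rk}\,\theta$ for the dimension of the coadjoint orbit of $\theta$.

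**Theorem 1.1.** *Let $G$ be any compact $p$-adic Lie group and $M$ a $kG$-module. For every $\theta\in\mathrm{SS}(M)$,*
$$\mathrm{Cdim}(M)\ \ge\ \tfrac12\,\mathrm{rk}\,\theta .$$

When $\mathfrak g$ is reductive, we call $M$ *nilpotent* if $\mathrm{AV}(M)$ lies in the nilpotent cone. Nilpotent modules are closed under subquotients and extensions, and for them the bound is attained.

**Theorem 1.2.** *Let $\mathfrak g$ be reductive and $M$ a nilpotent $kG$-module. Then*
$$\mathrm{Cdim}(M)=\tfrac12\dim\mathrm{AV}(M).$$
*If $\mathfrak g$ is an $F$-Lie algebra, this number is $\frac12[F:\mathbb Q_p]\dim\mathbb O$ for a nilpotent orbit $\mathbb O$ of $\mathfrak g\otimes_F\overline F$.*

Small modules are automatically nilpotent. This gives a sequence of gaps in the possible canonical dimensions.

**Corollary 1.3.** *Let $\mathfrak g$ be an absolutely simple $F$-Lie algebra, and let $\mu$ be the least codimension of a proper parabolic subalgebra of $\mathfrak g\otimes_F\overline F$. Every $kG$-module $M$ with $\mathrm{Cdim}(M)<\mu[F:\mathbb Q_p]$ is nilpotent. Hence its canonical dimension is $\frac12[F:\mathbb Q_p]\dim \mathbb O$ for some nilpotent orbit $\mathbb O$.*

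In type $E_8$, for example, $\mathrm{Cdim}(M)/[F:\mathbb Q_p]$ is $0$, $29$, $46$ or $56$, or else is at least $57$.

Our third theorem compares $\mathrm{AV}$ with the classical associated variety of an annihilator. Let $\Lambda=\mathbb Z_p[[G]]$, and let $\mathcal D(G)$ be the algebra of locally analytic $\mathbb Q_p$-valued distributions.

**Theorem 1.4.** *Let $\mathbf M$ be a $p$-torsion-free $\Lambda$-module. If $z\in U(\mathfrak g)$ annihilates $\mathcal D(G)\otimes_\Lambda\mathbf M$, then the principal symbol of $z$ vanishes on $\mathrm{AV}(\mathbf M/p\mathbf M)$.*

It follows that an infinitesimal character at a single embedding of $F$ forces nilpotence at all embeddings.

**Corollary 1.5.** *Let $\mathfrak g$ be a reductive $F$-Lie algebra, let $E/\mathbb Q_p$ be finite, and let $\Pi$ be an admissible $E$-Banach representation of $G$. Suppose that for one embedding $\sigma:F\to E$, the centre of $U(\mathfrak g\otimes_{F,\sigma}E)$ acts on $\Pi^{\mathrm{la}}$ by a character. Let $V$ be a non-zero subquotient of the reduction of a $G$-stable unit ball of $\Pi$. Then $V^\vee$ is nilpotent, and $V$ has GK-dimension $\frac12[F:\mathbb Q_p]\dim\mathbb O$ for some nilpotent orbit $\mathbb O$.*

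In particular, the GK-dimension of $\Pi$ is at most the dimension of the flag variety, the bound asked for in [DPS23, Remark 6.2].

Theorem 1.1 is proved in Section 6, and Theorem 1.2 in Section 7. Corollary 1.3 is proved in Section 8. Theorem 1.4 and Corollary 1.5 are proved in Section 9.

## 2. The period ring

A *test field* is an algebraically closed field $C\supseteq k$ that is complete for a non-trivial real valuation $v$, trivial on $k$. Write $\mathcal O_C\supset\mathfrak m_C$ for its valuation ring and maximal ideal, and pick $0\neq\varpi\in\mathfrak m_C$. For $\lambda>0$, the Gauss valuation on $W(\mathcal O_C)[1/p,1/[\varpi]]$ is
$$\gamma_\lambda\Big(\sum_j p^j[c_j]\Big)=\inf_j\big(j+\lambda v(c_j)\big).$$
Let $B$ be the completion with respect to all the $\gamma_\lambda$. It does not change when $v$ is rescaled. Put $B_a=B^{\varphi=p^a}$. We use the following results of [FF18].

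**Theorem 2.1.**

1. *Each $\gamma_\lambda$ is a valuation on $B$, finite on $B\setminus 0$. The function $\lambda\mapsto\gamma_\lambda(f)$ is concave, and $\gamma_\lambda(\varphi f)=\gamma_{p\lambda}(f)$.*
2. *The map $y\mapsto\log[y]$ is an isomorphism $1+\mathfrak m_C\to B_1$. For $a\geq1$, every element of $B_a$ is a product of $a$ elements of $B_1$.*
3. *The scheme $X=\mathrm{Proj}\bigoplus_{a\ge0}B_a$ is regular, Noetherian, of dimension one, and geometrically integral over $\mathbb Q_p$. Its line bundles are the $\mathcal O(a)$, which have degree $a$ and sections $B_a$. Every vector bundle is a direct sum of standard stable bundles $\mathcal O(r)$, $r\in\mathbb Q$. A bundle with all slopes $\le0$ has finite-dimensional $H^0$ over $\mathbb Q_p$, unchanged by enlarging $C$.*
4. *For $0\ne\alpha\in\mathfrak m_C$, the quotient $C_\alpha=B/(p-[\alpha])$ is an untilt of $C$ and is the residue field of a closed point of $X$ of degree one. Elements $\alpha$ whose valuations differ modulo $p^{\mathbb Z}$ give different points.*

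We often truncate the logarithm. Put
$$\ell_s(y)=\sum_{i=1}^{p^s}(-1)^{i-1}\frac{([y]-1)^i}{i},$$
so that $p^s\ell_s(y)$ is a polynomial in $[y]$ over $\mathbb Z_p$. If $0<\epsilon\le\min(1,\lambda v(y-1))$, then $\gamma_\lambda([y]-1)\ge\epsilon$. Hence there is a constant $A$, depending only on $\epsilon$, such that
$$\gamma_\lambda(\ell_s(y))\ge-A,\qquad \gamma_\lambda(\log[y]-\ell_s(y))\ge \epsilon p^s/2-A. \tag{2.1}$$

**Definition 2.2.** A *Higgs field* over $C$ is a $\mathbb Q_p$-linear map $\theta:\mathfrak g\to B_1$. Its *character* $\chi:\mathfrak g\to1+\mathfrak m_C$ is defined by $\theta=\log[\chi]$. Its *rank* $\mathrm{rk}\,\theta$ is the rank of the alternating form $\theta([x,y])$ over $\mathrm{Frac}\,B$.

Let $\mathbb E$ be the function field of $X$. For $0\ne t\in B_1$ we have $\theta/t\in\mathfrak g^*\otimes\mathbb E$, and $\mathrm{rk}\,\theta$ is the dimension of the coadjoint orbit of this element. By Theorem 2.1(3), $\overline{\mathbb Q}_p\otimes_{\mathbb Q_p}\mathbb E$ is a field.

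## 3. The singular support

Choose a lattice $L\subset\mathfrak g$ with $[L,L]\subseteq p^2L$ such that $\exp L$ is an open subgroup of $G$. We replace $G$ by this uniform subgroup, which does not alter canonical dimensions. Put $G_n=\exp(p^nL)$, and write $(g,g')=gg'g^{-1}g'^{-1}$.

The Campbell–Hausdorff formula [DDMS, Chapters 6 and 9] gives $(G_a,G_b)\subseteq G_{a+b+1}$. For $x\in p^aL$ and $y\in p^bL$ it also gives
$$e^xe^y\equiv e^{x+y}\pmod{G_{a+b}},\qquad e^xe^ye^{-x}\equiv e^{[x,y]}e^y\pmod{G_{a+b+\min(a,b)}}. \tag{3.1}$$

Let $J$ and $J_c$ be the maximal ideals of $kG$ and $kG_c$. Then $J_c\subseteq J^{p^c}$, and $G_{c+n}-1\subseteq J_c^{p^n}$. Fix a basis $x_1,\dots,x_D$ of $L$. The ring $\mathrm{gr}\,kG$ is polynomial on the symbols of the elements $e^{x_i}-1$, and $d=\mathrm{Cdim}(M)$ is the Krull dimension of $\mathrm{gr}\,M$; see [Tim26, §2]. In particular $\dim_kM/J^NM=O(N^d)$.

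For $x\in kG$ define
$$\deg x=\deg_Mx=\sup\{N: xJ^iM\subseteq J^{i+N}M\text{ for all }i\ge0\},$$
$$\mathrm{ord}_Mx=\sup\{N:xM\subseteq J^NM\}.$$
Thus $\deg(xy)\ge\deg x+\deg y$, and $\deg x\ge N$ for $x\in J^N$. Clearly $\deg x\le \mathrm{ord}_Mx$. The next lemma gives a reverse inequality.

**Lemma 3.1.** *Let $P$ be a power of $p$. If $\mathrm{ord}_Mx\ge(D+1)P$, then $\deg x\ge P$. Consequently the ideal $\{x:\deg x\ge P\}$ has codimension $O(P^{2d})$ in $kG$.*

*Proof.* Put $z_l=(e^{x_l}-1)^P$. Then $[z_l,kG]\subseteq J^{2P}$. For $i\ge DP$ we have $J^i=\sum_lz_lJ^{i-P}$, since this holds in $\mathrm{gr}\,kG$.

We prove $xJ^iM\subseteq J^{i+P}M$ by induction on $i$. For $i\le DP$ it follows from the hypothesis. For larger $i$,
$$xz_lJ^{i-P}M\subseteq z_lxJ^{i-P}M+J^{2P}J^{i-P}M\subseteq J^{i+P}M.$$
So the ideal contains the kernel of $kG\to\mathrm{End}_k(M/J^{(D+1)P}M)$, which gives the codimension. $\square$

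Let $R=k[[L]]$ be the completed group algebra of the *additive* group $L$, with group elements $\langle x\rangle$. Thus $R=k[[X_1,\dots,X_D]]$, where $X_i=\langle x_i\rangle-1$. The exponential extends to a continuous linear bijection $\iota:R\to kG$. For $f\in R$ put
$$f_n=\iota(f^{p^n})\in kG_n .$$
The map $f\mapsto f_n$ is additive, and $(f^p)_n=f_{n+1}$. By (3.1) it induces a ring homomorphism $R\to k[G_n/G_{2n}]$.

**Lemma 3.2.** *For $1\le c\le n$ we have $f_n\equiv (f_c)^{p^{n-c}}\pmod{J_c^{p^{n-1}}}$.*

*Proof.* Use induction on $n$, and put $y=(f_c)^{p^{n-c}}$. Modulo $J_c^{p^n}$ the group $G_{n+c}$ is trivial. So in this quotient of $kG_c$, the element $f_n$ is central and $f_{n+1}=f_n^p$. Hence $y^p-f_{n+1}=(y-f_n)^p=0$ there. $\square$

**Lemma 3.3.** *The limit*
$$v_M(f)=\lim_{n\to\infty}p^{-n}\deg f_n\in[0,\infty]$$
*exists. The function $e^{-v_M}$ is a power-multiplicative non-archimedean ring seminorm on $R$, with $v_M(1)=0$ and $v_M(X_i)\ge1$.*

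*Proof.* Put $a_n=p^{-n}\deg f_n$. Lemma 3.2 gives $a_n\ge\min(a_c,p^{c-1})$ for $n\geq c$, so $\liminf a_n\ge\limsup a_n$. Since $(fg)_n\equiv f_ng_n$ modulo $J^{p^{2n}}$, we have $v_M(fg)\ge v_M(f)+v_M(g)$. Together with $v_M(f^p)=pv_M(f)$, this gives power-multiplicativity. The remaining assertions are clear. $\square$

The character of a Higgs field extends to a continuous $k$-algebra homomorphism $\chi:R\to\mathcal O_C$.

**Definition 3.4.** The *singular support* $\mathrm{SS}(M)$ consists of the Higgs fields $\theta$, over all test fields, for which there is an $\epsilon>0$ with
$$v(\chi(f))\ge \epsilon\, v_M(f)\quad\text{for all }f\in R .$$
The *associated variety* $\mathrm{AV}(M)\subseteq\mathfrak g^*$ is the zero locus of all polynomials in $\mathrm{Sym}\,\mathfrak g$ that vanish on $\mathrm{SS}(M)$.

The variety $\mathrm{AV}(M)$ is a cone, because the spaces $B_a$ are linearly independent. If $G$ is abelian, then $\mathrm{SS}(M)$ consists of the characters that kill $\mathrm{Ann}(M)$, so it is the usual support.

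**Proposition 3.5.** *The singular support is independent of $L$, and is therefore stable under the coadjoint action of $G$. If $0\to M'\to M\to M''\to0$ is exact, then $\mathrm{SS}(M)=\mathrm{SS}(M')\cup\mathrm{SS}(M'')$.*

*Proof.* Call two functions *comparable* if each is at most a constant multiple of the other. Only the comparability class of $v_M$ matters in Definition 3.4. By Lemma 3.1, $v_M$ is comparable to $f\mapsto\liminf p^{-n}\mathrm{ord}_Mf_n$.

Let $L'\subseteq L$ be a second lattice, with corresponding objects $J'$ and $R'$, and suppose $p^aL\subseteq L'$. The identity $J^i=\sum z_lJ^{i-P}$, with $P=p^a$, gives a constant $A$ such that $J^{AN}M\subseteq J'^NM\subseteq J^NM$ for all $N$. So the two functions $v_M$ are comparable on $R'$. Since $f^{p^a}\in R'$ for every $f\in R$, they define the same singular support.

In the exact sequence, $\mathrm{ord}_{M''}\ge\mathrm{ord}_M$, and $\mathrm{ord}_{M'}\ge\mathrm{ord}_M-O(1)$ by the Artin–Rees property. Conversely $\mathrm{ord}_M(x^2)\ge\min(\mathrm{ord}_{M'}x,\mathrm{ord}_{M''}x)$. So $v_M$ is comparable to $\min(v_{M'},v_{M''})$, which gives the inclusion $\supseteq$.

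Now suppose $\theta$ lies in neither $\mathrm{SS}(M')$ nor $\mathrm{SS}(M'')$, and put $w=v\circ\chi$. For each $\epsilon>0$ there are $f',f''$ with
$$0<w(f')<\epsilon v_{M'}(f'),\qquad 0<w(f'')<\epsilon v_{M''}(f'').$$
After taking powers, $w(f')$ and $w(f'')$ differ by a factor of at most $2$. Then $f=f'f''$ satisfies $w(f)<3\epsilon\min(v_{M'}(f),v_{M''}(f))$. Hence $\theta\notin\mathrm{SS}(M)$. $\square$

Let $\Sigma$ be the set of valuations $w:R\to[0,\infty]$, possibly with non-zero kernel, such that $w\ge v_M$. This is the Berkovich spectrum of $(R,e^{-v_M})$. By [Ber90, Theorems 1.2.1 and 1.3.1], it is compact for pointwise convergence, and
$$v_M(f)=\min_{w\in\Sigma}w(f).$$
Each $w\in\Sigma$ equals $v\circ\chi_w$ for the character $\chi_w$ of some $\theta_w\in\mathrm{SS}(M)$. Every point of $\mathrm{SS}(M)$ arises in this way after rescaling $v$.

## 4. An interpolation lemma

The following statement links rank over $B$ with linear algebra in characteristic $p$. For fixed $h\geq1$, put $T_m=\{0,\dots,p^m-1\}^h$.

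**Proposition 4.1.** *Let $Q=(Q_{ij})$ be an $h\times h$ matrix with entries in $1+\mathfrak m_C$, and suppose $\det(\log[Q_{ij}])\ne0$. There is a constant $A$ such that, for all $m\ge2$, every function $T_m\to\mathcal O_C$ whose values have valuation at least $m^Ap^m$ is an $\mathcal O_C$-linear combination of the functions*
$$b\mapsto\prod_{i,j}Q_{ij}^{a_ib_j},\qquad a\in\mathbb N^h .$$

*Proof.* The idea is to recover the $p$-adic digits of $b$ by applying Cramer's rule in Witt vectors.

Give $\mathcal P=C[y_1,\dots,y_h]$ its Gauss valuation $v$. Let $\mathrm{ev}_b:\mathcal P\to C$ send $y_i$ to $\prod_jQ_{ij}^{b_j}$. The functions in the statement are $b\mapsto\mathrm{ev}_b(y^a)$.

By Theorem 2.1(2), we can write
$$\det(\log[Q_{ij}])=\prod_{i=1}^h\log[q_i],\qquad 1\neq q_i\in1+\mathfrak m_C.$$
Fix $\lambda>0$ with $\lambda v(q_i-1)<1$ for all $i$. For $\xi=(\xi_0,\xi_1,\dots)\in W(\mathcal P)$ put
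$$\gamma(\xi)=\inf_j\big(j+\lambda p^{-j}v(\xi_j)\big).$$
By the homogeneity of the Witt polynomials, $\gamma$ is ultrametric and satisfies $\gamma(\xi\xi')\ge\gamma(\xi)+\gamma(\xi')$. It equals $\gamma_\lambda$ on $W(\mathcal O_C)$.

We have $[q_i]-1=[q_i-1](1+z_i)$ with $z_i\in pW(C)$ and $\gamma(z_i)>0$. Therefore
$$\beta=\prod_i([q_i]-1)^{-1}\in W(C)\quad\text{satisfies}\quad\gamma(\beta)\ge-h .$$

Apply $\ell_s$ to $Q$ entrywise, and put
$$\Xi_j=p^{hs}\sum_i\mathrm{adj}(\ell_s(Q))_{ji}\,\ell_s(y_i)\ \in W(\mathcal O_C[y_1,\dots,y_h]).$$
In $B$ we have $\log[\mathrm{ev}_by_i]=\sum_j\log[Q_{ij}]\,b_j$. So Cramer's rule and (2.1) give
$$\gamma\Big(\mathrm{ev}_b\Xi_j-b_j\prod_ip^s\ell_s(q_i)\Big)\ge hs+\epsilon p^s/2-A_1,$$
where $\epsilon>0$ and $A_1$ are independent of $b$ and $s$. Choose $s$ minimal such that the right side is at least $hs+m+h$. Then $p^s=O(m)$.

Now multiply by $\beta$. Since $p^s\ell_s(q_i)/([q_i]-1)\in p^s+W(\mathfrak m_C)$, we obtain
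$$\mathrm{ev}_b(\beta\Xi_j)\in p^{hs}b_j+W(\mathfrak m_C)+\eta,\qquad\text{with }\eta\in W(C),\quad \gamma(\eta)\ge hs+m .$$
The first $hs+m$ Witt components of $\eta$ lie in $\mathfrak m_C$.

For $0\le i<m$, let $P_{ji}\in\mathcal P$ be the Witt component of $\beta\Xi_j$ of index $hs+i$. It follows that $\mathrm{ev}_b(P_{ji})$ lies in $\mathcal O_C$, and that it reduces to the $i$-th Witt component $b_{j,i}\in\mathbb F_p$ of $b_j\in W(\mathbb F_p)$. Since $\gamma(\beta\Xi_j)\ge-h$, we also have
$$v(P_{ji})\ge-\lambda^{-1}p^{hs+i}(hs+i+h).$$

For $b'\in T_m$ put
$$\Delta_{b'}=\prod_{j,i}\big(1-(P_{ji}-b'_{j,i})^{p-1}\big).$$
As $p^{hs}=O(m^h)$, we have $v(\Delta_{b'})\ge-m^Ap^m$ for a suitable constant $A$. The matrix $(\mathrm{ev}_b\Delta_{b'})_{b,b'}$ is congruent to the identity modulo $\mathfrak m_C$, so it is invertible over $\mathcal O_C$. Thus every function $T_m\to\mathcal O_C$ is obtained by evaluating a polynomial of valuation at least $-m^Ap^m$. Rescaling gives the result. $\square$

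## 5. Microlocalisation

Proposition 4.1 concerns one point of $\Sigma$. In this section we turn it into a statement about $v_M$, and then into a statement about $kG$.

Call a non-empty closed set $S\subseteq\Sigma$ a *peak set* if it has the following property. For every open $W\supseteq S$ and all $\epsilon,N>0$, there is an $s\in R$ with $v_M(s)<\infty$ such that
$$w(s)\le v_M(s)+\epsilon\ \text{ for }w\in S,\qquad w(s)\ge v_M(s)+N\ \text{ for }w\notin W .$$
The next lemma is a version of the usual construction of the Shilov boundary.

**Lemma 5.1.** *If $u\in R$ and $v_M(u)<\infty$, there is a $w\in\Sigma$ with $w(u)=v_M(u)$ such that $\{w\}$ is a peak set.*

*Proof.* The set $\Sigma$ is a peak set. By compactness, so is the intersection of any chain of peak sets.

Let $S$ be a peak set, and suppose that $w\mapsto w(f)$ has finite minimum $a$ on $S$, attained on $S'$. We claim that $S'$ is a peak set. Let $W\supseteq S'$, $\epsilon$ and $N$ be given. Replacing $f$ by a power, we may assume $w(f)>a+N+\epsilon$ on $S\setminus W$. Then
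$$W'=\{w(f)>a-\epsilon/2\}\cap\big(W\cup\{w(f)>a+N+\epsilon\}\big)$$
is an open neighbourhood of $S$. Choose $s$ for the data $(W',\epsilon/2,a+N+\epsilon)$. The function $w(sf)-v_M(s)-a$ is at least $-\epsilon/2$ everywhere, at most $\epsilon/2$ on $S'$, and at least $N+\epsilon$ outside $W$. So $sf$ proves the claim.

By the claim and Zorn's lemma, $\{w:w(u)=v_M(u)\}$ contains a minimal peak set. Every function $w\mapsto w(f)$ is constant on it, so it is a point. $\square$

For $h\le D$ and $a\in\mathbb N^h$, write $x_a=\sum_{i\le h}a_ix_i$. Put $q(a,b)=\langle[x_a,x_b]\rangle\in R$.

**Proposition 5.2.** *Suppose that $\det(\theta([x_i,x_j]))_{i,j\le h}\ne0$ for some $\theta\in\mathrm{SS}(M)$. There is a constant $A$ with the following property. Let $m\ge2$ and $K=m^Ap^m$. Then there are $u\in R$ with $\sigma=v_M(u)<\infty$, and elements $f_{ab}\in R$ for $a\in\mathbb N^h$ and $b\in T_m$, almost all zero, such that*
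$$v_M(f_{ab})\ge\sigma-K,\qquad v_M(e_{bb'})\ge\sigma+2,$$
*where $e_{bb'}=\sum_af_{ab}\,q(a,b')-\mathbf 1_{b=b'}\,u$ for $b,b'\in T_m$.*

*Proof.* Write $\Delta(w)=\det(\theta_w([x_i,x_j]))$, so that $\Delta(w_0)\ne0$ for some $w_0\in\Sigma$. We first find a peak point with the same property.

By (2.1) there are $\Omega\in W(R)$ and $t\ge0$ such that
$$\gamma_1\big(\Delta(w)-p^{-t}\chi_w(\Omega)\big)>\gamma_1(\Delta(w_0))\quad\text{for all }w\in\Sigma .$$
The infimum defining $\gamma_1(\chi_{w_0}(\Omega))$ is attained at some Witt component $\Omega_j\in R$. Lemma 5.1 gives a peak point $w$ with $w(\Omega_j)\le w_0(\Omega_j)$. Then $\gamma_1(p^{-t}\chi_w(\Omega))\le\gamma_1(\Delta(w_0))$, and so $\Delta(w)\ne0$.

Apply Proposition 4.1 to $Q_{ij}=\chi_w([x_i,x_j])$. Its conclusion descends to the valuation ring of $\mathrm{Frac}\,\chi_w(R)$, because $\mathcal O_C$ is faithfully flat over that ring. Apply it to the delta functions on $T_m$, multiplied by a suitable power of a fixed non-zero $Q_{ij}-1$. After clearing denominators and increasing $A$, we obtain $u',f'_{ab}\in R$ with
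$$w(u')<\infty,\qquad w(f'_{ab})>w(u')-K+1,\qquad w(e'_{bb'})=\infty,$$
where $e'_{bb'}$ is formed from $u'$ and the $f'_{ab}$.

Let $W$ be the set of $w'\in\Sigma$ such that $w'(f'_{ab})>w(u')-K+1$ and $w'(e'_{bb'})>w(u')+3$ for all indices. It is an open neighbourhood of $w$. Choose $s$ for the peak set $\{w\}$ and the data $(W,1,w(u')+3)$. Put $u=su'$ and $f_{ab}=sf'_{ab}$. Then
$$\sigma\le v_M(s)+w(u')+1,$$
$$v_M(f_{ab})\ge v_M(s)+w(u')-K+1,\qquad v_M(e_{bb'})\ge v_M(s)+w(u')+3 .$$
These give the required inequalities. $\square$

We now modify $\deg$ so that $u$ behaves like a unit.

**Lemma 5.3.** *Let $u\in R$ with $\sigma=v_M(u)<\infty$, and let $\Phi\subset R$ be finite. For all sufficiently large $c$ there is a function $\delta:kG_c\to[0,\infty]$ such that, for $x,y\in kG_c$ and $n\ge c$:*

1. *$\delta(1)=0$, $\ \delta(x+y)\ge\min(\delta(x),\delta(y))$, and $\delta(xy)\ge\delta(x)+\deg y$;*
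2. *$\delta(yx)\ge\delta(x)+ip^c$ if $y\in J_c^i$, $i\ge0$;*
3. *$\delta(f_nx)\ge\delta(x)+p^n\big(\min(v_M(f),\sigma+2)-1\big)$ if $f\in\Phi$;*
4. *$\delta(u_nx)=\delta(x)+p^n\sigma$.*

*In particular $\delta\ge\deg$, and $\delta$ is unchanged by multiplication by units on either side.*

*Proof.* Take $c$ so large that $p^{c-1}\ge2\sigma+2$ and
$$\deg f_c\ge p^c\big(\min(v_M(f),\sigma+2)-1\big)\quad\text{for }f\in\Phi.$$
Put $U=u_c$ and $\rho=p^c\sigma$. The sequence $\deg U^i$ is superadditive, and Lemma 3.2 gives $\deg U^{p^{n-c}}=\deg u_n$ for large $n$. Hence $\psi(i)=i\rho-\deg U^i$ is non-negative and $o(i)$.

Choose a non-decreasing function $\phi$ with $\phi(i+1)-\phi(i)\to0$ and $\liminf(\phi-\psi)=0$. If $\psi$ is bounded, the constant $\limsup\psi$ will do. Otherwise take the least concave majorant of $\psi$. This is $o(i)$, and it meets $\psi$ infinitely often, since otherwise it would eventually be affine and hence bounded. Define
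$$\delta_i(x)=\deg(U^ix)-i\rho+\phi(i),\qquad\delta(x)=\liminf_{i\to\infty}\delta_i(x).$$
Property (1) is immediate, and so is the identity $\delta(Ux)=\delta(x)+\rho$.

Let $\partial=[U,-]$ on $kG_c$. Its image lies in $J_c^{p^{c+1}}$, so $\partial(J_c^i)\subseteq J_c^{i+p^c}$. Therefore $\deg\partial^ly\ge lp^{2c}$. From $U^iy=\sum_l\binom il\partial^l(y)U^{i-l}$ and the monotonicity of $\phi$, we get
$$\delta_i(yx)\ge\min_{0\le l\le i}\big(\deg\partial^ly-l\rho+\delta_{i-l}(x)\big).$$
The numbers $\delta_j(x)$ are bounded below, and $p^{2c}-\rho\ge p^c(\sigma+1)$. So the terms with $l\ge i/2$ tend to infinity with $i$, and
$$\delta(yx)\ge\delta(x)+\min\big(\deg y,\ p^c(\sigma+1)\big).$$
This proves (2), and proves (3) for $n=c$.

For $n>c$, properties (3) and (4) follow by iteration and Lemma 3.2. Indeed, by (2) the error term in that lemma raises $\delta$ by at least $p^{n+c-1}>p^n(\sigma+1)$. $\square$

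## 6. The lower bound

*Proof of Theorem 1.1.* Let $d=\mathrm{Cdim}(M)$ and $h=\mathrm{rk}\,\theta$, and assume $h>0$. An alternating matrix of rank $h$ has a non-zero principal $h\times h$ minor. So Proposition 5.2 applies, after reordering the basis of $L$.

Fix $m\ge2$, and take $K,u,\sigma,f_{ab},e_{bb'}$ from that proposition. Let $m'$ be the least integer with $p^{m'}\ge2(K+1)$. Then
$$m'=m+O(\log m).$$
Apply Lemma 5.3 to $u$ and the set of all $f_{ab}$ and $e_{bb'}$, with $c$ so large that $p^c\ge\sigma+p^{m'}$.

**Claim.** *Let $j\ge c$ and $n\ge j+c$. Put $t_b=\exp(p^jx_b)$, and let $x=\sum_{b\in T_m}t_by_b$ with $y_b\in kG_{j+m'}$. If $\delta(x)\ge p^{n+m'}$, then $\delta(y_b)\ge p^{n-1+m'}$ for all $b$.*

To prove this, put $g_a=\exp(p^{n-j}x_a)\in G_c$. Modulo $G_{n+m'}$, the element $g_a$ centralises $G_{j+m'}$, and (3.1) gives $g_at_bg_a^{-1}\equiv q(a,b)_n\,t_b$. Hence
$$z_a:=\sum_{b'}q(a,b')_n\,t_{b'}y_{b'}\equiv g_axg_a^{-1}\pmod{J^{p^{n+m'}}},$$
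and so $\delta(z_a)\ge p^{n+m'}$.

Choose $b$ with $\delta(y_b)$ minimal; we may assume this value is finite. Modulo $J^{p^{2n}}$,
$$\sum_a(f_{ab})_n\,z_a\equiv u_nt_by_b+\sum_{b'}(e_{bb'})_n\,t_{b'}y_{b'} .$$
By Lemma 5.3, the left side has $\delta\ge p^n(p^{m'}+\sigma-K-1)$. So does the error in the congruence, by the choice of $c$. On the right side, the first term has $\delta$ exactly $p^n\sigma+\delta(y_b)$, and every other term has strictly larger $\delta$. Therefore
$$\delta(y_b)\ge p^n(p^{m'}-K-1)\ge p^{n-1+m'},$$
which proves the claim.

Now let $l\ge1$ and $N=2c+l(m'+1)$. Consider the $p^{hml}$ products
$$\exp(p^{c}x_{b_0})\,\exp(p^{c+m'}x_{b_1})\cdots\exp(p^{c+(l-1)m'}x_{b_{l-1}}),\qquad b_0,\dots,b_{l-1}\in T_m .$$
Suppose that a $k$-linear combination of them has $\deg\ge p^{N+m'}$. Apply the claim successively with $(j,n)=(c+im',N-i)$ for $i=0,\dots,l-1$. We find that every coefficient has $\delta>0$, and is therefore zero.

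So these products are linearly independent modulo $\{x:\deg x\ge p^{N+m'}\}$. By Lemma 3.1,
$$p^{hml}=O\big(p^{2dl(m'+1)}\big)\quad\text{as }l\to\infty .$$
Hence $hm\le2d(m'+1)$. Letting $m\to\infty$ gives $h\le2d$. $\square$

## 7. Nilpotent modules

For the upper bound we count the parameters needed to define a Higgs field. For a real-valued field $\kappa$ whose residue field $\tilde\kappa$ contains $k$, put
$$\mathrm{Ab}(\kappa)=\dim_{\mathbb Q}\big(v(\kappa^\times)\otimes\mathbb Q\big)+\mathrm{trdeg}(\tilde\kappa/k).$$
This number is monotone in $\kappa$, and is unchanged by completion and by algebraic extension. By Abhyankar's inequality, adjoining one element increases it by at most one. For a Higgs field $\theta$, put
$$\mathrm{Ab}(\theta)=\mathrm{Ab}\big(k(\chi(x_1),\dots,\chi(x_D))\big).$$

**Lemma 7.1.** *There is a $\theta\in\mathrm{SS}(M)$ with $\mathrm{Ab}(\theta)\ge \mathrm{Cdim}(M)$.*

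*Proof.* Let $d=\mathrm{Cdim}(M)$, and identify $\mathrm{gr}\,kG$ with $k[X_1,\dots,X_D]$. We may assume that $X_1,\dots,X_d$ are algebraically independent modulo $\mathrm{Ann}(\mathrm{gr}\,M)$.

Let $0\neq f\in k[X_1,\dots,X_d]$ vanish to order $j$ at the origin. For large $n$, the symbol of $f_n$ is the $p^n$-th power of the initial form of $f$. This does not annihilate $\mathrm{gr}\,M$, so $v_M(f)=j$.

Thus $v_M$ is additive on products of such $f$. It follows that the closed sets $\{w\in\Sigma:w(f)=v_M(f)\}$ have the finite intersection property. A point $w$ of their intersection induces the order valuation on $k(X_1,\dots,X_d)$, for which $\mathrm{Ab}=d$. $\square$

The next proposition bounds $\mathrm{Ab}(\theta)$ in terms of a Zariski tangent bundle.

**Proposition 7.2.** *Let $s=(s_1,\dots,s_N)$, with $s_i\in B_{a_i}$ and $a_i\ge0$, be a tuple that includes $\theta(x_1),\dots,\theta(x_D)$. Let $H_1,\dots,H_q\in\mathbb Q_p[S_1,\dots,S_N]$ be homogeneous for the weights $a_i$, with $H_l(s)=0$. Let $\mathcal T$ be the kernel of the Jacobian map*
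$$dH(s):\bigoplus_i\mathcal O(a_i)\longrightarrow\bigoplus_l\mathcal O(\deg H_l)$$
*on $X$. If every coherent subsheaf of $\mathcal T$ has degree at most $e$, then $\mathrm{Ab}(\theta)\le e$.*

*Proof.* Let $\kappa=k(\chi(x_1),\dots,\chi(x_D))$. By Theorem 2.1(3) we may enlarge $C$, and so assume that $v(\varpi)\notin\mathbb Q\,v(\kappa^\times)$. Let $C_0$ be the completed algebraic closure of $k(\varpi)$ in $C$.

*Step 1: cutting down $\mathcal T$.* Suppose that the sum $\mathcal T^+$ of the summands of positive slope is non-zero. Every subsheaf of $\mathcal T$ of maximal degree contains $\mathcal T^+$. Some coordinate $\mathcal T^+\to\mathcal O(a_j)$ is non-zero, and so is non-zero at the point defined by some $\alpha\in\mathfrak m_{C_0}$. Requiring this coordinate to vanish at that point lowers the maximal degree of a subsheaf.

After at most $e$ such steps we obtain pairs $(j_i,\alpha_i)$ such that
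$$\mathcal T'=\{\xi\in\mathcal T:\xi_{j_i}\text{ vanishes at }\alpha_i\text{ for all }i\}$$
has all slopes $\le0$.

Tilting [Sch12] matches the complete algebraically closed fields between $C_0$ and $C$ with those between $(C_0)_\alpha$ and $C_\alpha$. It preserves value groups and residue fields. Adjoin the values $s_{j_i}(\alpha_i)\in C_{\alpha_i}$ one at a time. We obtain a complete algebraically closed field $C_0\subseteq C'\subseteq C$ such that
$$s_{j_i}(\alpha_i)\in C'_{\alpha_i}\ \text{ for all }i,\qquad\mathrm{Ab}(C')\le e+1 .$$
It suffices to prove $\kappa\subseteq C'$, because then $\mathrm{Ab}(\kappa)+1\le\mathrm{Ab}(C')$ by the choice of $\varpi$. Suppose not.

*Step 2: nearby conjugates.* Since $C'$ is algebraically closed, the tensor norm on $C\widehat\otimes_{C'}C$ is multiplicative [BY13, Theorem 9]. This ring therefore has no non-trivial idempotents, so its Berkovich spectrum $Z$ is connected [Ber90, Corollary 7.4.2].

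A point $z\in Z$ gives two embeddings of $C$ in a test field $C_z$, agreeing on $C'$. Regard the first as an inclusion, call the second $\sigma_z$, and put $\xi_z=\sigma_z(s)-s$. For a tuple, let $\gamma$ denote the minimum of $\gamma_1$ on its entries.

The function $z\mapsto e^{-\gamma(\xi_z)}$ is continuous. Indeed, on approximating $s$ by Witt vectors, it becomes a uniform limit of finite maxima of continuous functions. It vanishes at the point given by multiplication $C\widehat\otimes C\to C$. It is non-zero at the tensor norm, because $\kappa\not\subseteq C'$. Hence $\gamma(\xi_z)$ takes all sufficiently large real values.

The $\mathbb Q_p$-space $H^0(X,\mathcal T')$ is finite-dimensional, so $\gamma$ takes only countably many values on it. Choose $r\in\mathbb R$ not among them. For each large $n$, choose $z_n$ with $\gamma(\xi_{z_n})=r+n$, and put $\eta_n=p^{-n}\xi_{z_n}$. Then $\gamma(\eta_n)=r$, and the $j_i$-th entry of $\eta_n$ is divisible by $p-[\alpha_i]$. Since $H(s)=H(s+\xi_{z_n})=0$, Taylor's formula gives
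$$\gamma\big(dH(s)\eta_n\big)\ge n-O(1).$$

*Step 3: passing to the limit.* Fix a non-principal ultrafilter. Let $C^*$ be the ring of bounded sequences in $\prod C_{z_n}$, modulo those tending to zero along the ultrafilter. It is a test field containing $C$.

Consider sequences $(f^{(n)})$ in the period rings of the $C_{z_n}$ such that $\inf_n\gamma_\lambda(f^{(n)})>-\infty$ for every $\lambda$. If a term $p^j[c]$ has $\gamma_{\lambda/2}\geq -A$ and $\gamma_{2\lambda}\ge-A$, with $A\ge0$, then it has $\gamma_\lambda\ge|j|/2-2A$. So such a sequence is approximated by sums $\sum_{|j|\le t}p^j[c_{j,n}]$ with each $(c_{j,n})_n$ bounded. The approximation is uniform in $n$ and on compact ranges of $\lambda$.

The map on Witt vectors induced by $\prod\mathcal O_{C_{z_n}}\to\mathcal O_{C^*}$ therefore extends to a ring homomorphism from these sequences to the period ring of $C^*$. This homomorphism commutes with $\varphi$, and $\gamma_\lambda$ of an image is the ultralimit of the $\gamma_\lambda(f^{(n)})$.

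By Theorem 2.1(1), the entries of $(\eta_n)$ are sequences of this kind, and so are the relevant quotients by $p-[\alpha_i]$. The image $\eta$ of $(\eta_n)$ is thus a section of $\mathcal T'$ over $C^*$, with $\gamma(\eta)=r$. But enlarging $C$ does not change $H^0(X,\mathcal T')$. This contradicts the choice of $r$. $\square$

**Proposition 7.3.** *If $\mathfrak g$ is reductive and $\theta$ is nilpotent, then $\mathrm{Ab}(\theta)\le\frac12\mathrm{rk}\,\theta$.*

*Proof.* We may assume $\theta\ne0$. Identify $\mathfrak s=[\mathfrak g,\mathfrak g]$ with a subspace of $\mathfrak g^*$ by the Killing form, and let $\mathbf G$ be its adjoint group. Since $\overline{\mathbb Q}_p\otimes\mathbb E$ is a field, the orbit $\mathbb O$ containing $\theta/t$ is defined over $\mathbb Q_p$. Put $2r=\dim\mathbb O=\mathrm{rk}\,\theta$.

Sending an element to its Jacobson–Morozov parabolic $\mathfrak s_{\ge0}$ defines a morphism $\mathbb O\to\mathcal F$ to a projective $\mathbb Q_p$-variety of parabolic subalgebras. Let $Y\subseteq\mathcal F\times\mathfrak g^*$ be the closure of its graph. Over $\overline{\mathbb Q}_p$,
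$$Y=\mathbf G\times_{\mathbf P}\mathfrak s_{\ge2}\ \subseteq\ \mathbf G\times_{\mathbf P}\mathfrak s_{\ge1}=T^*\mathcal F .$$
So $Y$ is smooth and contains $\mathbb O$ as a dense open subset. The canonical symplectic form of $T^*\mathcal F$ restricts to a regular $2$-form $\omega$ on $Y$. This form has weight one under scaling of the fibres, and on $\mathbb O$ it is the Kirillov form up to sign; compare [Pan91].

Embed $\mathcal F$ in $\mathbb P^N$. The point of $\mathcal F(\mathbb E)$ attached to $\theta/t$ extends to a morphism $X\to\mathcal F$. This morphism is given by a tuple $\pi\in B_a^{N+1}$ without common zeros. We apply Proposition 7.2 to $s=(\pi,\theta)$, taking the $H_l$ to be bihomogeneous generators of the ideal of $Y$.

The Euler vector $(\pi,0)$ gives an exact sequence
$$0\to\mathcal O\to\mathcal T\to\mathcal T_Y\to0 .$$
On the open set $t\ne0$, the bundle $\mathcal T_Y$ is the pullback of the tangent bundle of $Y$ along $(\pi,\theta/t)$. These pullbacks are glued by the scaling action.

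Thus $\mathcal T_Y$ has rank $2r$, and $\omega$ gives a generically invertible map $\mathcal T_Y\to\mathcal T_Y^\vee\otimes\mathcal O(1)$. Taking degrees gives $\deg\mathcal T_Y\le r$.

The action of $\mathbf G$ gives a generically surjective map $\mathfrak s\otimes\mathcal O\to\mathcal T_Y$. So every quotient of $\mathcal T_Y$ has non-negative degree. Hence every subsheaf of $\mathcal T_Y$, and therefore of $\mathcal T$, has degree at most $r$. $\square$

Suppose now that $\mathfrak g$ is an $F$-Lie algebra. Identify $\mathfrak g^*$ with the $F$-linear dual by means of the trace. Then $\theta/t$ is a linear form $\theta_F$ on $\mathfrak g\otimes_F\mathbb E_F$, where $\mathbb E_F=F\otimes_{\mathbb Q_p}\mathbb E$ is a *field*. Consequently
$$\mathrm{rk}\,\theta=[F:\mathbb Q_p]\cdot\dim(\text{orbit of }\theta_F). \tag{7.1}$$
For reductive $\mathfrak g$, the Higgs field $\theta$ is nilpotent exactly when $\theta_F$ is.

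*Proof of Theorem 1.2.* The variety $\mathrm{AV}(M)$ is stable under the adjoint group, in which the image of $G$ is Zariski dense. There are finitely many nilpotent orbits, so $\mathrm{AV}(M)$ is the union of the closures of the orbits meeting $\mathrm{SS}(M)$. Thus
$$\dim\mathrm{AV}(M)=\max_{\theta\in\mathrm{SS}(M)}\mathrm{rk}\,\theta .$$
Theorem 1.1 gives $\mathrm{Cdim}(M)\ge\frac12\dim\mathrm{AV}(M)$. Lemma 7.1 and Proposition 7.3 give the reverse inequality. The last assertion follows from (7.1). $\square$

## 8. Gaps in canonical dimension

*Proof of Corollary 1.3.* Suppose that $\theta\in\mathrm{SS}(M)$ is not nilpotent. Over an algebraic closure, the centraliser of $\theta_F$ lies in the centraliser of its semisimple part, which is a proper Levi subalgebra. So the orbit of $\theta_F$ has dimension at least $2\mu$. By (7.1) and Theorem 1.1, $\mathrm{Cdim}(M)\ge\mu[F:\mathbb Q_p]$. The second assertion follows from Theorem 1.2. $\square$

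**Example 8.1.** For the exceptional types, the tables in [CM93] leave the following possibilities for $\mathrm{Cdim}(M)/[F:\mathbb Q_p]$ below $\mu$.

| Type | $\mu$ | Values not excluded |
|---|---|---|
| $G_2$ | 5 | 0, 3, 4 |
| $F_4$ | 15 | 0, 8, 11, 14 |
| $E_6$ | 16 | 0, 11 |
| $E_7$ | 27 | 0, 17, 26 |
| $E_8$ | 57 | 0, 29, 46, 56 |

In every type, the first gap is a Bernstein inequality. An infinite-dimensional module has canonical dimension at least $\frac12[F:\mathbb Q_p]\dim\mathbb O_{\min}$, where $\mathbb O_{\min}$ is the minimal non-zero orbit.

These restrictions also bound Krull dimension. By [Tim26, Proposition 8.3], the Krull dimension of a module is less than the number of distinct canonical dimensions of its non-zero subquotients. So the Krull dimension of a nilpotent module is less than the number of distinct dimensions of nilpotent orbits of $\mathfrak g\otimes_F\overline F$. This bound does not depend on $F$.

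## 9. Banach representations

In this section $k=\mathbb F_p$ and $M=\mathbf M/p\mathbf M$, where $\mathbf M$ is $p$-torsion-free.

For small rational $\tau>0$, filter $\Lambda$ by giving $p$ degree $1$ and each $e^{x_i}-1$ degree $\tau$. Write $\nu_\tau$ for the resulting valuation, and $\mathcal D_\tau$ for the completion of $\Lambda[1/p]$. By [ST03, §4], $\mathcal D_\tau$ is a $\mathcal D(G)$-algebra, and
$$\mathrm{gr}\,\Lambda=(\mathrm{gr}\,kG)[\pi],\qquad\mathrm{gr}\,\mathcal D_\tau=(\mathrm{gr}\,kG)[\pi^{\pm1}],$$
where $\pi$ is the symbol of $p$. Put $\mathrm{Fil}^a\mathbf M=(\mathrm{Fil}^a\Lambda)\mathbf M$, and filter $\mathcal D_\tau\otimes\mathbf M$ likewise. For $y\in\Lambda$, let $\deg_\tau y$ be the supremum of those $b$ such that $y\,\mathrm{Fil}^a\mathbf M\subseteq\mathrm{Fil}^{a+b}\mathbf M$ for all $a$.

Part (1) of the next lemma is essentially contained in [Sor26, §§2 and 5].

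**Lemma 9.1.** *For all sufficiently small $\tau$:*

1. *the filtration on $\mathbf M$ is induced from that of $\mathcal D_\tau\otimes_\Lambda\mathbf M$;*
2. *with $c_0=1/(p(D+1))$, every $y\in\Lambda$ satisfies*
$$\min(\tau\deg_M\bar y,\ c_0)\le\deg_\tau y\le\tau\deg_M\bar y .$$

*Proof.* (1) Choose three terms of a filtered free resolution of $M$ whose graded complex is exact. Since $\mathbf M$ is $p$-torsion-free, they lift to an exact sequence $P_2\to P_1\to P_0\to\mathbf M\to0$. Multiply the degrees of the basis vectors by $\tau$.

Once these degrees are all less than $1$, the lifted maps are filtered, and the graded complex is the original one with $\pi$ adjoined. It is exact at $P_1$. By completeness, $P_1\to P_0$ is strict, both over $\Lambda$ and over $\mathcal D_\tau$. Thus $\mathrm{gr}\,\mathbf M=(\mathrm{gr}\,M)[\pi]$ injects into $\mathrm{gr}(\mathcal D_\tau\otimes\mathbf M)=(\mathrm{gr}\,M)[\pi^{\pm1}]$.

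(2) The image of $\mathrm{Fil}^a\mathbf M$ in $M$ is $J^{\lceil a/\tau\rceil}M$. This gives the upper bound.

For the lower bound, let $\epsilon$ be the minimum in the statement. Choose a power $P$ of $p$ with $c_0<\tau P\le1/(D+1)$, and put $z_l=(e^{x_l}-1)^P$. If $a\le D\tau P$, then $a+\epsilon\le1$, and so
$$y\,\mathrm{Fil}^a\mathbf M\subseteq\mathrm{Fil}^{a+\epsilon}\mathbf M+p\mathbf M=\mathrm{Fil}^{a+\epsilon}\mathbf M.$$
For larger $a$ we have
$$\mathrm{Fil}^a\Lambda=p\,\mathrm{Fil}^{a-1}\Lambda+\sum_lz_l\,\mathrm{Fil}^{a-\tau P}\Lambda,\qquad [y,z_l]\in\mathrm{Fil}^{2\tau P}\Lambda .$$
The same inclusion then follows by induction on $a$, as in Lemma 3.1. $\square$

*Proof of Theorem 1.4.* The group ring $\mathbb F_p[\mathfrak g]$ of the additive group $\mathfrak g$ is perfect. Its ring of Witt vectors is the $p$-adic completion of $\mathbb Z_p[\mathfrak g]$. We extend $v_M$ from $\mathbb F_p[L]$ to $\mathbb F_p[\mathfrak g]$ by the rule $v_M(f^p)=pv_M(f)$.

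Let $\lambda\in[1,2]$ be rational, and put $\tau_n=\lambda p^{-n}$. For $\Psi\in\mathbb Z_p[\mathfrak g]$ and large $n$, define $\Psi_n\in\Lambda$ by sending $\langle x\rangle$ to $\exp(p^nx)$. Put
$$\mathbf v(\Psi)=\liminf_n\deg_{\tau_n}\Psi_n .$$
We have $\nu_{\tau_n}(g-1)\ge i+1$ for $g\in G_{n+i}$. So (3.1) shows that $\mathbf v(\Psi\Psi')\ge\mathbf v(\Psi)+\mathbf v(\Psi')$. The function $\mathbf v$ is ultrametric, and it extends by continuity to $W(\mathbb F_p[\mathfrak g])$. Lemma 9.1 gives
$$\mathbf v(p\Psi)=\mathbf v(\Psi)+1,\qquad\min(\lambda v_M(\bar\Psi),c_0)\le\mathbf v(\Psi)\le\lambda v_M(\bar\Psi).$$
Apply the lower bound to $[f^{1/p^i}]$, raise to the power $p^i$, and let $i\to\infty$. This gives
$$\mathbf v(p^j[f])=j+\lambda v_M(f). \tag{9.1}$$

Let the symbol of $z$ be the homogeneous polynomial $H(x_1,\dots,x_D)$, of degree $a$. Put
$$\Omega=p^{as}H\big(\ell_s(\langle x_1\rangle),\dots,\ell_s(\langle x_D\rangle)\big)\in\mathbb Z_p[\mathfrak g],$$
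and write $\Omega=\sum_jp^j[\omega_j]$.

In $\mathcal D_{\tau_n}$, the logarithm series of $\exp(p^nx_i)$ converges to $p^nx_i$, and it satisfies the estimates (2.1) with $\epsilon=1$. The lower order terms of $p^{na}z$ have valuation at least $n-O(1)$. So for large $n$,
$$\nu_{\tau_n}\big(p^{-as}\Omega_n-p^{na}z\big)\ge p^s/2-A,$$
where $A$ is independent of $s$ and $\lambda$. Since $z$ annihilates $\mathcal D_{\tau_n}\otimes\mathbf M$, Lemma 9.1(1) gives
$$\mathbf v(\Omega)\ge as+p^s/2-A. \tag{9.2}$$

Suppose that $H(\theta_w)\ne0$ for some $w\in\Sigma$. By (2.1), for all large $s$ and all $\lambda\in[1,2]$,
$$\min_j\big(j+\lambda v_M(\omega_j)\big)\le\gamma_\lambda(\chi_w(\Omega))=as+\gamma_\lambda(H(\theta_w))\le as+A',$$
where $A'$ is independent of $s$ and $\lambda$. For given $s$, the minimum on the left is attained at a single $j$ for all but finitely many $\lambda$. For such a rational $\lambda$, it equals $\mathbf v(\Omega)$ by (9.1). This contradicts (9.2) when $s$ is large. $\square$

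*Proof of Corollary 1.5.* Let $\mathbf M$ be the dual of the unit ball, viewed as a $\Lambda$-module. The dual of $\Pi^{\mathrm{la}}$ is $\mathcal D(G)\otimes_\Lambda\mathbf M$, by [ST03, Theorem 7.1].

Let $H$ be a non-zero homogeneous invariant of positive degree in $\mathrm{Sym}(\mathfrak g\otimes_{F,\sigma}E)$. By hypothesis, $H$ is the symbol of an element of $Z(U(\mathfrak g))\otimes E$ that annihilates this dual. The norm of that element from $E$ to $\mathbb Q_p$ also annihilates the dual, and its symbol is the norm of $H$.

Let $\theta\in\mathrm{SS}(\mathbf M/p\mathbf M)$. By Theorem 1.4, the element $H(\theta/t)$ of the field $E\otimes\mathbb E$ has norm zero, so it is zero. Thus $\theta_F$ becomes nilpotent under the embedding $\mathbb E_F\to E\otimes\mathbb E$ induced by $\sigma$. Hence $\theta$ is nilpotent.

Finally, $V^\vee$ is a subquotient of $\mathbf M/p\mathbf M$. Proposition 3.5 and Theorem 1.2 complete the proof. $\square$
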